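\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\low}{low}

\title{Correlation Clustering with Vector Costs:\\ a Polylogarithmic Approximation for Every Symmetric Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Correlation Clustering one partitions a graph whose edges are marked ``similar'' or ``dissimilar'' and pays for the edges whose marks the partition contradicts. Local objectives charge each such edge to its endpoints and take the $\ell_q$ norm of the resulting vector. On arbitrary graphs, the published approximation ratios are polynomial in the number $n$ of vertices for every fixed $q>1$, and so is the integrality gap of the natural relaxation. We give a randomized polynomial-time $O(\log^{18}n)$ approximation for all $q\in[1,\infty]$. This is a special case of a more general theorem: if the edges have arbitrary nonnegative cost vectors in $\mathbb R^K$, then any symmetric norm of the total cost can be approximated within $O(\log^{17}n\cdot\log(nK))$ in polynomial time. The theorem also gives polylogarithmic approximations for Multilayer Correlation Clustering and for robust (min-max) $s$-$t$ Cut, Multiway Cut and Multicut with $K$ scenarios in undirected graphs. Robust $s$-$t$ Cut is known to be hard to approximate within $\log^{1-\eps}K$.
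\end{abstract}

\section{Introduction}

Correlation Clustering, introduced by Bansal, Blum and Chawla~\cite{BBC}, models the task of grouping items from noisy pairwise comparisons. The input is a graph on $n$ vertices with positive (``similar'') and negative (``dissimilar'') edges. A clustering disagrees with a positive edge if it separates the endpoints, and with a negative edge if it does not. The total weight of disagreements can be approximated within $O(\log n)$~\cite{CGW,DEFI}.

A small total may hide a large burden on a few vertices. Puleo and Milenkovic~\cite{PM} therefore proposed to minimize the $\ell_q$ norm of the \emph{disagreements vector}, which lists the weight of disagreeing edges at each vertex. For arbitrary graphs, Charikar, Gupta and Schwartz~\cite{CGS} gave an $O(\sqrt n)$ approximation for $q=\infty$. Kalhan, Makarychev and Zhou~\cite{KMZ} gave an $\tilde O(n^{\frac12-\frac1{2q}})$ approximation for all $q$. They also showed that the natural convex relaxation has an almost matching integrality gap, even for $s$-$t$ cuts.

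The vertices are only one possible list of parties who pay for disagreements. The parties could also be groups of users, layers of a network, or scenarios for uncertain weights. In each case an edge has a vector of $K$ nonnegative costs, and we want the sum of these vectors over the disagreeing edges to have a small norm. For the $\ell_\infty$ norm and $s$-$t$ cuts, this is the robust $s$-$t$ Cut problem.

\medskip\noindent\textbf{Our contributions.} We show that all these problems have polylogarithmic approximations.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time $O(\log^{17}n\cdot\log(nK))$ approximation algorithm for Correlation Clustering with $K$-dimensional vector costs on arbitrary graphs, under any symmetric norm. The instance may also specify pairs of vertices that must be separated.
\end{theorem}

Taking one coordinate per vertex gives the local objectives.

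\begin{corollary}
There is a randomized polynomial-time $O(\log^{18}n)$ approximation algorithm for minimizing the $\ell_q$ norm of the disagreements vector on arbitrary weighted graphs, for every $q\in[1,\infty]$. The hidden constant does not depend on $q$.
\end{corollary}

For $q=2$, this replaces the ratio $\tilde O(n^{1/4})$ of~\cite{KMZ}. Taking no negative edges gives cut problems, and taking one coordinate per layer gives the multilayer problem.

\begin{corollary}
Undirected $s$-$t$ Cut, Multiway Cut and Multicut with $K$ cost scenarios, and Multilayer Correlation Clustering with $K$ layers, have randomized polynomial-time $O(\log^{17}n\cdot\log(nK))$ approximation algorithms under every symmetric norm, including $\ell_\infty$.
\end{corollary}

A polylogarithmic loss is necessary. Kasperski and Zieli\'nski~\cite{KZ} proved that robust $s$-$t$ Cut has no $\log^{1-\eps}K$ approximation for any $\eps>0$, unless NP has quasi-polynomial-time algorithms. We have not optimized the exponents, and the exponent in our running time is very large.

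The proof has two parts. The first is a recursive rounding scheme for a lift-and-project relaxation. It writes a threshold cut, approximately, as a union of intersections of bisectors of nearby pairs of points. It then rounds each bisector after conditioning on the separation of its pair. One level of recursion loses only a factor $1+O(1/\log n)$ in expectation, and there is enough independence for every coordinate of the cost to be concentrated. The depth is $\Theta(\log n/\log\log n)$, so the full relaxation has quasi-polynomial size. The second part finds, in polynomial time, a polynomial-size portion of the relaxation that suffices for the rounding.

\medskip\noindent\textbf{Previous work.} On unweighted complete graphs, local objectives have constant-factor approximations~\cite{PM,CGS,KMZ}. On arbitrary graphs, the ratios of~\cite{CGS,KMZ} are the best published ones that we know; see~\cite{RSDON} for a recent account of the case $q=\infty$. Miyauchi, Adriaens, Bonchi and Tatti~\cite{MABT} introduced Multilayer Correlation Clustering and gave an $O(K\log n)$ approximation. Robust $s$-$t$ Cut is strongly NP-hard for constant $K$~\cite{ABV}. Averaging the scenarios gives ratio $K$, and~\cite{KZ} asked whether this is best possible. We know of no earlier ratio for this problem that is subpolynomial in both $n$ and $K$.

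The closest results in spirit are the quasi-polynomial-time polylogarithmic approximations for shortest paths with vector costs by Li, Xu and Zhang~\cite{LXZ} and by Makarychev, Ovsiankin and Tani~\cite{MOT}. Like them, we bound moments level by level in a recursion tree. We also use several standard ideas: conditioning in LP hierarchies~\cite{SA,LS}, McShane's formula for Lipschitz extension~\cite{McS}, exponentially distributed radii and shifts~\cite{Bar,MPX}, guessing top-$k$ sums~\cite{CS}, and the dyadic argument of Rademacher and Menshov. Guruswami and Sinop~\cite{GS} had the idea of solving only the part of a hierarchy that the rounding reads. Their solver recurses over the adaptive stages of the rounding. We need a different method because our number of stages grows with $n$.

\section{Preliminaries}

An instance consists of a set $V$ of $n$ vertices, sets $E^+$ and $E^-$ of positive and negative undirected edges, and a set $D$ of pairs of distinct vertices. A pair of vertices may carry one edge of each sign. We are also given nonnegative integer cost functions $c_1,\dots,c_K$ on $E=E^+\sqcup E^-$. We write $c_i(y)=\sum_e c_i(e)y(e)$. For a partition $\cP$ of $V$, the vector $\cost(\cP)$ has coordinates
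\[
\cost_i(\cP)=\sum_{e\text{ in disagreement with }\cP}c_i(e).
\]
A norm on $\mathbb R^K$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. We assume that the norm can be evaluated efficiently.

\begin{definition}
A partition is feasible if it separates every pair in $D$. Correlation Clustering with vector costs asks for a feasible partition $\cP$ that minimizes $\|\cost(\cP)\|$.
\end{definition}

Let $\Top_k(b)$ be the sum of the $k$ largest coordinates of a vector $b$.

\begin{theorem}[Fan~\cite{Fan}]\label{thm:fan}
If $b,b'\in\mathbb R^K_{\ge0}$ and $\Top_k(b)\le\Top_k(b')$ for all $k$, then $\|b\|\le\|b'\|$ for every symmetric norm.
\end{theorem}

\begin{lemma}[see~\cite{MPX,MPVX}]\label{lem:ties}
Let $b_1,b_2,\dots$ be finitely many reals, and let $\xi_1,\xi_2,\dots$ be independent exponential variables with mean $\nu$. Let $X$ be the number of indices $a$ for which $b_a-\xi_a$ is within $\delta$ of its minimum. Then $\Pr(X>k)\le(1-e^{-\delta/\nu})^k$ for all integers $k\ge0$. Hence $\bE X\le e^{\delta/\nu}$.
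\end{lemma}
\begin{proof}
We may assume that there are more than $k$ indices. Condition on the $(k+1)$-st smallest value and on which $k$ indices have smaller values. By memorylessness, these $k$ values lie below it by independent amounts, each stochastically at least an exponential variable with mean $\nu$. If $X>k$, then all $k$ amounts are at most $\delta$.
\end{proof}

A set in place of an argument denotes a uniform average. Thus $f(A)=\frac1{|A|}\sum_{a\in A}f(a)$, and $d(v,A)$ and $d(A,B)$ are average distances. We assume that $n$ exceeds a suitable absolute constant, since otherwise we can enumerate all partitions. We fix the parameters
\[
L=\lceil\log_2n\rceil,\qquad \eps=\frac1L,\qquad Z=5000L^4,\qquad \Lambda=Z^2,\qquad \Delta_j=Z^{-j-1},\qquad w_j=12L^2\Delta_{j+1}.
\]
Let $J$ be the least integer with $Z^J\ge n^4$. Note that $J\le L$ and $\eps\Delta_j=5000L^3\Delta_{j+1}$.

\section{Convex Relaxation}

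Let $\cK$ be the set of powers of two in $[1,K]$. A \emph{profile} is a list of nonnegative integers $(T_k)_{k\in\cK}$. It is a guess for the values $\Top_k$ of the optimal cost vector.

The relaxation depends on a profile and on a rooted forest. The forest has one root $\rho_a$ for each $a\in V$, at depth $0$. Every other node is labeled by a pair $(A,B)$ of nonempty subsets of $V$.

The global variables are distances $x(u,v)$ and vectors $y^{ik},z^{ik}\in\mathbb R^E_{\ge0}$, for $i\le K$ and $k\in\cK$. We put $\bar x(e)=x(e)$ for $e\in E^+$ and $\bar x(e)=1-x(e)$ for $e\in E^-$. Each node $\rho$ has a \emph{mass} $m_\rho$, distances $d_\rho(u,v)$, a function $f_\rho:V\to\mathbb R$, and vectors $y^{ik}_\rho\in\mathbb R^{E^+}_{\ge0}$. Program (P) consists of the following linear constraints, for all $u,v,i,k$.

\begin{itemize}
\item[(P1)] $x$ is a pseudometric on $V$, $x\le1$, and $x(u,v)=1$ for $\{u,v\}\in D$.
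\item[(P2)] $\bar x\le y^{ik}+z^{ik}$, \ $c_i(y^{ik})\le T_k/k$, \ and $\sum_{i'} c_{i'}(z^{i'k})\le T_k$.
\item[(P3)] For every node $\rho$: $d_\rho$ is a pseudometric on $V$, and $|f_\rho(u)-f_\rho(v)|\le d_\rho(u,v)\le m_\rho$.
\item[(P4)] For every node $\rho$: $d_\rho\le y_\rho^{ik}+z^{ik}$ on $E^+$, and $c_i(y^{ik}_\rho)\le m_\rho T_k/k$.
\item[(P5)] For every root $\rho=\rho_a$: $m_\rho=1$, $d_\rho=x$, $f_\rho=x(\cdot,a)$, and $y^{ik}_\rho=y^{ik}$ on $E^+$.
\item[(P6)] For every child $\rho'$ of $\rho$ with label $(A,B)$: $d_{\rho'}\le d_\rho$, \ $y^{ik}_{\rho'}\le y^{ik}_\rho$, and
\[
m_{\rho'}=d_\rho(A,B),\qquad f_{\rho'}(v)=\tfrac12\big(d_\rho(v,A)-d_\rho(v,B)\big).
\]
\end{itemize}

One may think of $x$ as the average over a distribution on clusterings. A child restricts its parent's average to the event that random points of $A$ and $B$ are separated, and the mass is the probability that remains. The constraints say that the bisector function $f_{\rho'}$ is Lipschitz in the restricted metric, whose budget is proportional to its mass. The variables $z^{ik}$ account for the few coordinates that exceed $T_k/k$.

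\begin{claim}\label{cl:valid}
If a feasible partition $\cP^*$ satisfies $\Top_k(\cost(\cP^*))\le T_k$ for all $k\in\cK$, then (P) is feasible for every forest.
\end{claim}
\begin{proof}
Let $x(u,v)\in\{0,1\}$ indicate that $\cP^*$ separates $u$ and $v$. Set $d_\rho=m_\rho x$, where $m_\rho$ and $f_\rho$ are given by (P5) and (P6). Then $m_{\rho'}=m_\rho x(A,B)\le m_\rho$. The expression $x(u,a)-x(u,b)-x(v,a)+x(v,b)$ vanishes if $x(a,b)=0$ or $x(u,v)=0$, so its absolute value is at most $2x(a,b)x(u,v)$. Averaging over $a\in A$ and $b\in B$ gives $|f_{\rho'}(u)-f_{\rho'}(v)|\le d_{\rho'}(u,v)$.

If $\cost_i(\cP^*)\le T_k/k$, set $y^{ik}=\bar x$, $y_\rho^{ik}=d_\rho$ and $z^{ik}=0$. Otherwise set $z^{ik}=\bar x$, $y^{ik}=0$ and $y^{ik}_\rho=0$. The second case occurs for fewer than $k$ indices $i$, so $\sum_i c_i(z^{ik})\le T_k$. The other constraints are immediate.
\end{proof}

We now specify which children the rounding needs. For a node $\rho$, define two \emph{slack} functions
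\[
\sigma^\pm_\rho(v,a)=d_\rho(v,a)\pm(1-\eps)\big(f_\rho(a)-f_\rho(v)\big).
\]
They are linear in the variables. Each satisfies the triangle inequality $\sigma(v,a)\le\sigma(v,u)+\sigma(u,a)$, and by (P3),
\begin{equation}\label{eq:slack}
\eps\, d_\rho(v,a)\le\sigma^\pm_\rho(v,a)\le2m_\rho .
\end{equation}

\begin{definition}
Let $U\subseteq V$, let $\sigma$ be a slack function, and let $w>0$. A $w$-anchor system for $(U,\sigma)$ is a list of at most $n^2$ nonempty sets $A\subseteq U$, called anchors. Each anchor has a price $p_A\in\mathbb R$ and an audience $Y_A\subseteq U$. With $g(v)=\min_A(\sigma(v,A)+p_A)$, we require for all $v\in U$ and all anchors $A$:
\begin{itemize}
\item[(A1)] $|g(v)|\le400Lw$;
\item[(A2)] if $\sigma(v,A)+p_A\le g(v)+w/2$, then $v\in Y_A$;
\item[(A3)] if $v\in Y_A$, then $\sigma(v,A)\le801Lw$.
\end{itemize}
\end{definition}

Call a node $\rho$ of depth $j$ \emph{light} if $m_\rho\le4Z\Delta_j$. All roots are light.

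\begin{definition}
An anchored solution consists of a forest of depth at most $J$, a feasible solution of (P), and a domain $U_\rho\subseteq V$ for each node, with $U_\rho=V$ at the roots. In addition, each light node $\rho$ of depth $j<J$ has:
\begin{itemize}
\item $w_j$-anchor systems $\cA_\rho$ for $(U_\rho,\sigma^+_\rho)$ and $\cB_\rho$ for $(U_\rho,\sigma^-_\rho)$;
\item for each pair $(A,B)\in\cA_\rho\times\cB_\rho$ with $Y_A\cap Y_B\ne\varnothing$, a separate child $\rho_{AB}$ with label $(A,B)$ whose domain contains $Y_A\cap Y_B$.
\end{itemize}
\end{definition}

The children $\rho_{AB}$ are again light. Indeed, take $v\in Y_A\cap Y_B$. By (A3) and~\eqref{eq:slack}, both $d_\rho(v,A)$ and $d_\rho(v,B)$ are at most $801Lw_j/\eps\le2\Delta_j$. So the mass of the child is $d_\rho(A,B)\le4\Delta_j=4Z\Delta_{j+1}$.

All singletons, at price zero, form an anchor system for suitable audiences. This choice gives a forest with $n^{O(J)}$ nodes. Sections~\ref{sec:solve} and~\ref{sec:anchors} prove that polynomial time is enough.

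\begin{theorem}\label{thm:solve}
There is a deterministic polynomial-time algorithm that, given a profile, finds either an anchored solution or a forest for which (P) is infeasible.
\end{theorem}

\section{Correlation Clustering on Arbitrary Graphs}

In this section we prove the following rounding theorem and deduce Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:round}
Given an anchored solution, a randomized algorithm finds a feasible partition $\cP$ in expected time polynomial in the size of the solution. With probability at least $1/2$, for all $k\in\cK$,
\[
\Top_k(\cost(\cP))\le O(L^{17}\log(nK))\,T_k .
\]
\end{theorem}

\subsection{The Algorithm}

The procedure $\textsc{Cut}(\rho,F)$ receives a light node $\rho$ of depth $j$ and a function $F$ that differs from $f_\rho$ by a constant. It returns an approximation to $\{v\in U_\rho:F(v)\le0\}$. It is based on McShane's formulas $F(v)=\min_a(d_\rho(v,a)+F(a))$ and $-F(v)=\min_b(d_\rho(v,b)-F(b))$.

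\medskip\noindent\textbf{Procedure} $\textsc{Cut}(\rho,F)$.
\begin{enumerate}
\item If $j=J$, return $\{v\in U_\rho:F(v)\le0\}$.
\item For $A\in\cA_\rho$ and $B\in\cB_\rho$, draw independent exponential shifts $\xi_A,\xi_B$ with mean $L\Delta_{j+1}$. Put
\begin{align*}
\alpha_A(v)&=d_\rho(v,A)+(1-\eps)F(A)+p_A-\xi_A, & \alpha(v)&=\min_A\alpha_A(v),\\
\beta_B(v)&=d_\rho(v,B)-(1-\eps)F(B)+p_B-\xi_B, & \beta(v)&=\min_B\beta_B(v).
\end{align*}
Let $\cA(v)=\{A:\alpha_A(v)\le\alpha(v)+5\Delta_{j+1}\}$, and define $\cB(v)$ from $\beta$ in the same way. Repeat this step until all shifts are at most $5L^2\Delta_{j+1}$ and $|\cA(v)|,|\cB(v)|\le L$ for all $v\in U_\rho$.
\item Draw $\theta$ uniformly from $[-\Delta_j,\Delta_j]$. For each pair with $Y_A\cap Y_B\neq\varnothing$, let
\[
F_{AB}=\tfrac12(\alpha_A-\beta_B)-\theta,\qquad S_{AB}=\textsc{Cut}(\rho_{AB},F_{AB}).
\]
\item Return the set of $v\in U_\rho$ for which there is an $A$ with $v\in Y_A$ such that $v\in S_{AB}$ for every $B$ with $v\in Y_B$.
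\end{enumerate}
The recursive calls are legal, since by (P6) the function $F_{AB}$ differs from $f_{\rho_{AB}}$ by a constant.

\medskip\noindent\textbf{Main algorithm.} Fix an order on $V$.
\begin{enumerate}
\item For $a\in V$, draw independent exponential shifts $\xi_a$ with mean $L\Delta_0$, and put $F_a=x(\cdot,a)-4\Delta_0-\xi_a$. Let $\cR(u)$ be the set of vertices $a$ with $|F_a(u)|\le2\Delta_0$ that precede every $a'$ with $F_{a'}(u)<-2\Delta_0$. Repeat this step until all shifts are at most $5L^2\Delta_0$ and $|\cR(u)|\le L$ for all $u$.
\item Let $S_a=\textsc{Cut}(\rho_a,F_a)$. Assign each vertex to the first set $S_a$ that contains it, and output the resulting partition $\cP$.
\end{enumerate}

\subsection{Analysis}

Each attempt at drawing shifts succeeds with probability at least $1-1/n$. This follows by a union bound from three estimates. A shift is too large with probability $e^{-5L}\le n^{-5}$. By Lemma~\ref{lem:ties}, a list $\cA(v)$ or $\cB(v)$ is too long with probability at most $(5\eps)^L\le n^{-3}$. Finally, given $F_a(u)\le2\Delta_0$, the event $F_a(u)\ge-2\Delta_0$ has probability at most $4\eps$ by memorylessness, independently for different $a$. Hence $\Pr(|\cR(u)|>L)\le(4\eps)^L\le n^{-3}$.

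Consider a call of depth $j<J$ and a vertex $v\in U_\rho$. By the definition of the slacks,
\begin{equation}\label{eq:scores}
\begin{aligned}
\alpha_A(v)&=\phantom{-}(1-\eps)F(v)+\sigma^+_\rho(v,A)+p_A-\xi_A,\\
\beta_B(v)&=-(1-\eps)F(v)+\sigma^-_\rho(v,B)+p_B-\xi_B .
\end{aligned}
\end{equation}
Since $(6+5L^2)\Delta_{j+1}\le w_j/2$, property (A2) gives
\begin{equation}\label{eq:audience}
\alpha_A(v)\le\alpha(v)+6\Delta_{j+1}\ \Longrightarrow\ v\in Y_A,\qquad
\beta_B(v)\le\beta(v)+6\Delta_{j+1}\ \Longrightarrow\ v\in Y_B .
\end{equation}
Let $M_j=(1+4\eps)\Delta_j$.

\begin{lemma}\label{lem:sandwich}
Let $S$ be the output of $\textsc{Cut}(\rho,F)$ at depth $j$, and let $v\in U_\rho$. If $F(v)<-M_j$, then $v\in S$. If $F(v)>M_j$, then $v\notin S$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. The case $j=J$ is clear. Let $j<J$ and $G=\frac12(\alpha(v)-\beta(v))-\theta$. We have $400Lw_j+5L^2\Delta_{j+1}\le\eps\Delta_j$. So (A1) and~\eqref{eq:scores} give
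\[
|G-(1-\eps)F(v)|\le(1+\eps)\Delta_j .
\]
Also $(1-\eps)M_j-(1+\eps)\Delta_j\ge\eps\Delta_j>M_{j+1}$. Let $A^*$ and $B^*$ attain $\alpha(v)$ and $\beta(v)$. By~\eqref{eq:audience}, $v$ is in the audience of both.

If $F(v)<-M_j$, then $F_{A^*B}(v)\le G<-M_{j+1}$ for every $B$ with $v\in Y_B$. By induction $v\in S_{A^*B}$ for all these $B$, so $v\in S$. If $F(v)>M_j$, then $F_{AB^*}(v)\ge G>M_{j+1}$ for every $A$ with $v\in Y_A$. By induction $v\notin S_{AB^*}$ for all these $A$, so $v\notin S$.
\end{proof}

By this lemma, $a\in S_a$, so $\cP$ is a partition of $V$. Every $v\in S_a$ satisfies $x(v,a)\le(6+5L^2)\Delta_0<1/4$. Thus all clusters have $x$-diameter less than $1/2$. It follows that $\cP$ is feasible, and that every negative edge $e$ in disagreement has $\bar x(e)\ge1/2$.

To bound the cost of positive edges, we pass them down the forest. Fix an orientation $e=(u,v)$ of each positive edge. We define a set $E_\rho\subseteq E^+$ for each node that is called.

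\medskip\noindent\textbf{Long edges.} An edge is \emph{long at the top} if $x(e)>\eps\Delta_0$. An edge $e\in E_\rho$, where $\rho$ has depth $j<J$, is \emph{long at $\rho$} if $d_\rho(e)>\eps\Delta_{j+1}$. An edge is not passed on from a place where it is long.

\medskip\noindent\textbf{Short edges.} If $e=(u,v)$ is not long at the top, we put it in $E_{\rho_a}$ for all $a\in\cR(u)$. If $e\in E_\rho$ is not long at $\rho$ and $j<J$, we put it in $E_{\rho_{AB}}$ whenever
\[
A\in\cA(u),\qquad B\in\cB(u),\qquad |F_{AB}(u)|\le(1+5\eps)\Delta_{j+1}.
\]
The functions $\alpha_A,\beta_B,\alpha,\beta$ are $1$-Lipschitz with respect to $d_\rho$. So by~\eqref{eq:audience}, both $u$ and $v$ are in the audience of every anchor in $\cA(u)$ and $\cB(u)$. In particular, by induction, both endpoints of every edge of $E_\rho$ lie in $U_\rho$.

\begin{lemma}\label{lem:charge}
Every positive edge cut by $\cP$ is long at the top, or is long at some node, or belongs to $E_\rho$ for a node $\rho$ of depth $J$.
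\end{lemma}
\begin{proof}
Let $e=(u,v)$ be cut by $\cP$ and not long at the top. The first set $S_a$ that meets $\{u,v\}$ contains exactly one of them. By Lemma~\ref{lem:sandwich}, $|F_a(u)|\le M_0+\eps\Delta_0\le2\Delta_0$, and no earlier $a'$ has $F_{a'}(u)<-2\Delta_0$. So $e\in E_{\rho_a}$.

Now suppose that $e\in E_\rho$ is cut by the output $S$ of $\rho$, that $\rho$ has depth $j<J$, and that $e$ is not long at $\rho$. It suffices to show that $e$ is passed to a child whose output also cuts it.

Fix an endpoint $v'\in\{u,v\}$. Consider the $0/1$ matrix with rows $\{A:v'\in Y_A\}$ and columns $\{B:v'\in Y_B\}$, whose entries indicate whether $v'\in S_{AB}$. Then $v'\in S$ if and only if some row consists of ones. Let $A^*,B^*$ attain $\alpha(v'),\beta(v')$. Every $A\notin\cA(u)$ satisfies
\[
\alpha_A(v')>\alpha(v')+(5-2\eps)\Delta_{j+1}\ge\alpha(v')+4M_{j+1}.
\]
So $A^*\in\cA(u)$, and a row $A\notin\cA(u)$ has $F_{AB}(v')>F_{A^*B}(v')+2M_{j+1}$ in every column $B$. By Lemma~\ref{lem:sandwich}, such a row is entrywise at most row $A^*$. In the same way, $B^*\in\cB(u)$, and every column $B\notin\cB(u)$ is entrywise at least column $B^*$. Deleting these rows and columns does not affect the existence of a row of ones. So for both endpoints $v'$,
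\[
v'\in S\iff v'\in\bigcup_{A\in\cA(u)}\ \bigcap_{B\in\cB(u)}S_{AB}.
\]
Hence some $S_{AB}$ with $A\in\cA(u)$ and $B\in\cB(u)$ cuts $e$. Lemma~\ref{lem:sandwich} gives $|F_{AB}(u)|\le M_{j+1}+\eps\Delta_{j+1}$, so $e\in E_{\rho_{AB}}$.
\end{proof}

\begin{lemma}\label{lem:pass}
Condition on all random choices made before the calls of depth $j<J$. Let $\rho$ be called at depth $j$, and let $e\in E_\rho$. Then $e$ is passed to at most $L^2$ children of $\rho$, and to at most $\exp(16\eps)/Z$ children in expectation.
\end{lemma}
\begin{proof}
Step 2 guarantees the first bound. For a single attempt at Step 2, Lemma~\ref{lem:ties} and independence give $\bE[|\cA(u)|\cdot|\cB(u)|]\le\exp(10\eps)$. Conditioning on success increases this by a factor of at most $(1-1/n)^{-1}\le\exp(\eps)$. Given the shifts, each pair satisfies the condition on $F_{AB}(u)$ with probability at most $(1+5\eps)/Z$ over $\theta$.
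\end{proof}

Since $j\le L$, it follows that for every positive edge $e$ and every $j\le J$,
\begin{equation}\label{eq:copies}
\bE\,\big|\{\rho\text{ of depth }j:e\in E_\rho\}\big|=O(LZ^{-j})=O(LZ\Delta_j).
\end{equation}
Next we prove concentration. Define
\[
X^{ik}_j=\frac1{\Delta_j}\sum_{\rho\text{ of depth }j}\ \sum_{e\in E_\rho}c_i(e)\,y^{ik}_\rho(e).
\]

\begin{lemma}\label{lem:conc}
With probability at least $1-1/n$, we have $X^{ik}_j\le O(L^3Z^2\log(nK))\,T_k/k$ for all $i$, $k$ and $j<J$.
\end{lemma}
\begin{proof}
Fix $i,k$ and drop the superscripts. If $T_k=0$, then $X_j=0$ by (P4). Otherwise let $Q=4L^2Z^2T_k/k$. By (P2) and (P5), $X_0\le LZT_k/k\le Q$.

Condition on all choices made before depth $j$. Then $X_{j+1}=\sum_\rho X_\rho$, where $X_\rho$ is the contribution of the children of a node $\rho$ called at depth $j$. The variables $X_\rho$ are independent. Since $\rho$ is light, Lemma~\ref{lem:pass}, (P4) and (P6) give
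\[
0\le X_\rho\le\frac{L^2m_\rho T_k/k}{\Delta_{j+1}}\le Q,\qquad \sum_\rho\bE X_\rho\le\exp(16\eps)X_j .
\]
For $0\le\eta\le\eps/Q$ we have $\exp(\eta X_\rho)\le1+\exp(\eps)\eta X_\rho$. Multiplying the expectations and removing the conditioning, we get
\[
\bE\exp(\eta X_{j+1})\le\bE\exp\big(\exp(17\eps)\,\eta X_j\big).
\]
Take $\eta=\exp(-17)\eps/Q$ and apply this inequality $j\le L$ times. The parameter never exceeds $\eps/Q$, so $\bE\exp(\eta X_j)\le\bE\exp(\eps X_0/Q)\le\exp(1)$. By Markov's inequality, $X_j>(1+3\ln(nK))/\eta$ with probability at most $(nK)^{-3}$. A union bound over $i,k,j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Each node is called at most once, which gives the running time. By~\eqref{eq:copies}, some edge reaches depth $J$ with probability $O(n^2LZ^{-J})\le1/n$. Suppose that this does not happen. By Lemma~\ref{lem:charge}, every edge $e$ in disagreement then has $\bar x(e)\ge1/(LZ)$, or belongs to some $E_\rho$ of depth $j<J$ with $d_\rho(e)/\Delta_j\ge1/(LZ)$. By (P2) and (P4), for every $i$ and $k$,
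\[
\cost_i(\cP)\le LZ\Big(\frac{T_k}k+\sum_{j<J}X_j^{ik}\Big)+h_{ik},
\]
where
\[
h_{ik}=LZ\Big(c_i(z^{ik})+\sum_{j<J}\frac1{\Delta_j}\sum_{\rho\text{ of depth }j}\ \sum_{e\in E_\rho}c_i(e)z^{ik}(e)\Big).
\]
In the event of Lemma~\ref{lem:conc}, the first term is $O(L^5Z^3\log(nK))\,T_k/k=O(L^{17}\log(nK))\,T_k/k$. By~\eqref{eq:copies} and (P2), $\bE\sum_ih_{ik}=O(L^3Z^2)T_k$. By Markov's inequality, with probability at least $3/4$ we have $\sum_ih_{ik}=O(L^{11}|\cK|)T_k$ for all $k\in\cK$. Summing the bound on $\cost_i(\cP)$ over the $k$ largest coordinates proves the theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\cP^*$ be an optimal partition. If its cost is zero, let all $T_k=0$. Otherwise let $T_k$ be the least power of two that is at least $\Top_k(\cost(\cP^*))$. There are polynomially many possible values of $T_1$, and $T_{2k}\in\{T_k,2T_k\}$. So we can enumerate a polynomial-size list of profiles that contains this one.

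For each profile we run the algorithm of Theorem~\ref{thm:solve}. If it returns an anchored solution, we round it $L$ times. We output the best partition found. By Claim~\ref{cl:valid}, the profile of $\cP^*$ yields an anchored solution. So with probability at least $1-1/n$, some partition $\cP$ satisfies the bound of Theorem~\ref{thm:round} for this profile. For any $k'\le K$, choose $k\in\cK$ with $k\le k'<2k$. Then
\[
\Top_{k'}(\cost(\cP))\le2\Top_k(\cost(\cP))\le O(L^{17}\log(nK))\Top_{k'}(\cost(\cP^*)).
\]
Theorem~\ref{thm:fan} completes the proof.\qed

\section{Solving the Relaxation in Polynomial Time}\label{sec:solve}

In this section we prove Theorem~\ref{thm:solve}. We solve (P), add the children that the current solution needs, and repeat. The difficulty is that new children change the solution, which then needs other children. We control this in two ways. A convex objective limits the total movement of the solution. A data structure chooses anchors that rarely have to be replaced, unless their audiences are small.

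The data structure receives, in each round, a matrix $s\in[0,\Lambda]^{N\times N}$, where $N\le n$ is fixed. We call the sequence of matrices \emph{admissible} if the following hold. Every matrix satisfies $s(v,a)\le s(v,u)+s(u,a)$. Every index $v$ is either \emph{present}, with $s(v,v)=0$, or \emph{absent}, with its whole row and column equal to $\Lambda$. Present indices stay present.

\begin{theorem}\label{thm:anchors}
There are absolute constants $C,C'$ and a deterministic algorithm, polynomial-time in each round, that maintains at most $n^2$ anchors for any admissible sequence. An anchor $A$ is a fixed nonempty set of present indices with a fixed integer capacity $N_A\in[1,N]$. It is alive during an interval of rounds, and has a price $p_A$ that may change. In each round, for present $v$ and alive $A$, put
\[
g(v)=\min_{A\text{ alive}}\big(s(v,A)+p_A\big),\qquad Y_A=\{v\text{ present}:s(v,A)+p_A\le g(v)+1\}.
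\]
Then:
\begin{itemize}
\item[(a)] $|p_A|\le400L$, and $g(v)\le400L$ for all present $v$.
\item[(b)] The union of the sets $Y_A$ over the life of $A$ has at most $N_A$ elements.
\item[(c)] The sum of $(N_A/N)^C$ over the alive anchors is at most $C'$. Over all anchors created so far, it is at most $C'\Lambda(1+R/N^2)$, where $R$ is the total number of changes of entries so far.
\end{itemize}
\end{theorem}

We prove this theorem in Section~\ref{sec:anchors}.

\subsection{The Algorithm}

Every node $\rho$ has a fixed capacity $N_\rho$ and a growing domain $U_\rho$. Its \emph{weight} is $W_\rho=Z^{-8j}N_\rho^{2C}$, where $j$ is its depth. Initially the forest consists of the roots, with $N_\rho=n$ and $U_\rho=V$. Nodes are never removed.

A node of depth $j<J$ stores two $N_\rho\times N_\rho$ matrices $s^+$ and $s^-$, initially filled with $\Lambda$. It runs one copy of the algorithm of Theorem~\ref{thm:anchors} on each. Every vertex of $U_\rho$ receives a permanent index, and we identify it with that index. For each sign and each ordered pair of distinct $v,a\in U_\rho$, let
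\[
\bar s^\pm(v,a)=\min\big(\sigma^\pm_\rho(v,a)/w_j,\ \Lambda-1\big),\qquad \phi=\Lambda-1-\bar s^\pm(v,a).
\]
We call $\phi$ a \emph{tracked function} and give it weight $W_\phi=W_\rho/N_\rho^2$. It is a convex function of the variables of (P), and it takes values in $[0,\Lambda]$ on the feasible region.

\medskip\noindent\textbf{One round.}
\begin{enumerate}
\item Minimize $\Phi=\sum_\phi W_\phi\phi^2$ over (P) for the current forest. If (P) is infeasible, report this and stop.
\item At each node of depth less than $J$, update both matrices as follows. Set $s^\pm(v,v)=0$ for $v\in U_\rho$. For distinct $v,a\in U_\rho$, if $s^\pm(v,a)-\bar s^\pm(v,a)\notin[\frac14,\frac12]$, set $s^\pm(v,a)=\bar s^\pm(v,a)+\frac38$. Give the matrices to the two copies of the anchor algorithm, and let $\cA_\rho,\cB_\rho$ be their alive anchors.
\item At each node processed in Step 2, consider each $(A,B)\in\cA_\rho\times\cB_\rho$ with $Y_A\cap Y_B\ne\varnothing$. If this pair of anchors has no child yet, create the child $\rho_{AB}$ with capacity $\min(N_A,N_B)$. Add $Y_A\cap Y_B$ to the domain of $\rho_{AB}$.
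\item If Step 3 changed nothing, output the current solution and stop.
\end{enumerate}

\subsection{Analysis}

By Theorem~\ref{thm:anchors}(b), no domain exceeds its capacity. The matrices are admissible. Indeed, $\bar s^\pm$ satisfies the triangle inequality, so for distinct present indices
\[
s(v,a)\le\bar s(v,a)+\tfrac12\le\big(\bar s(v,u)+\tfrac14\big)+\big(\bar s(u,a)+\tfrac14\big)\le s(v,u)+s(u,a).
\]
The other cases are trivial.

\begin{lemma}\label{lem:correct}
If the algorithm stops in Step 4, it has found an anchored solution.
\end{lemma}
\begin{proof}
Consider a light node of depth $j<J$ and one of the two signs. By~\eqref{eq:slack}, $\sigma\le8Z\Delta_j\le(\Lambda-1)w_j$. So the truncation in $\bar s$ is inactive, and $0\le s-\sigma/w_j\le\frac12$ on $U_\rho\times U_\rho$. Multiply the prices by $w_j$. Then (A1) follows from Theorem~\ref{thm:anchors}(a) and $\sigma\ge0$. An anchor that is within $w_j/2$ of the minimum for $\sigma$ is within $1$ of the minimum for $s$, which gives (A2). If $v\in Y_A$, then $s(v,A)\le800L+1$, which gives (A3). The required children exist, with the required domains, because Step 3 changed nothing.
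\end{proof}

Consider the first $H$ rounds, assuming that (P) is feasible in all of them. Let $W$ be the total weight of the nodes after round $H$. Let $n_\phi$ be the number of times that the entry corresponding to $\phi$ is set in Step 2, not counting the first time.

\begin{lemma}\label{lem:move}
$\sum_\phi W_\phi n_\phi\le512\Lambda^2\log_2^2(2H)\,W$.
\end{lemma}
\begin{proof}
Let $\Phi_\tau$ be the objective in round $\tau$, let $\omega_\tau$ be the solution found, and let $\mathrm{val}_\tau=\Phi_\tau(\omega_\tau)$. A node has at most $2N_\rho^2$ tracked functions, so $\mathrm{val}_\tau\le2\Lambda^2W$.

Let $\tau<\tau'$. The restriction of $\omega_{\tau'}$ to the older variables is feasible in round $\tau$, and $\Phi_\tau(\omega_{\tau'})\le\mathrm{val}_{\tau'}$. The midpoint $\omega$ of this restriction and $\omega_\tau$ is also feasible in round $\tau$. Since $\phi$ is convex and nonnegative,
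\[
\phi(\omega)^2\le\tfrac12\big(\phi(\omega_\tau)^2+\phi(\omega_{\tau'})^2\big)-\tfrac14\big(\phi(\omega_\tau)-\phi(\omega_{\tau'})\big)^2 .
\]
Together with $\Phi_\tau(\omega)\ge\mathrm{val}_\tau$, this gives
\begin{equation}\label{eq:move}
\sum_{\phi\text{ tracked in round }\tau}W_\phi\big(\phi(\omega_\tau)-\phi(\omega_{\tau'})\big)^2\le2(\mathrm{val}_{\tau'}-\mathrm{val}_\tau).
\end{equation}
Sum~\eqref{eq:move} over all dyadic intervals $[\tau,\tau']=[b2^l,(b+1)2^l]\subseteq[1,H]$, where $b,l\ge0$ are integers. For each $l$ the right side telescopes, so the total is at most $4\Lambda^2W\log_2(2H)$.

Between two consecutive settings of its entry, $\phi$ changes by more than $1/8$. That period splits into at most $2\log_2(2H)$ dyadic intervals, and $\phi$ is tracked throughout. By the Cauchy--Schwarz inequality, the squared changes of $\phi$ over these intervals add up to at least $1/(128\log_2(2H))$. Different periods of the same $\phi$ use different intervals. The lemma follows.
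\end{proof}

\begin{lemma}\label{lem:weight}
If $H\le2^{L^2}$, then $W\le2n^{2C+1}$.
\end{lemma}
\begin{proof}
Fix a node $\rho$. Its two matrices undergo $R_\rho\le2N_\rho^2+\sum_{\phi\text{ at }\rho}n_\phi$ changes of entries in total. The weight of a child $\rho_{AB}$ is at most
\[
Z^{-8}W_\rho\,(N_A/N_\rho)^C(N_B/N_\rho)^C .
\]
Charge the child to the anchor of its pair that was created later, breaking ties arbitrarily. The other anchor was alive in the round of that creation. By the two parts of Theorem~\ref{thm:anchors}(c), the children of $\rho$ have total weight at most $Z^{-8}W_\rho\,C'^2\Lambda(2+R_\rho/N_\rho^2)$. Now sum over $\rho$, add the weight of the roots, and apply Lemma~\ref{lem:move}:
\[
W\le n^{2C+1}+O\big(Z^{-8}\Lambda^3\log^2(2H)\big)\,W .
\]
The coefficient of $W$ is $O(Z^{-2}L^4)$, which is at most $1/2$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
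Every node has weight at least $Z^{-8J}\ge(Zn^4)^{-8}$. By Lemma~\ref{lem:weight}, the forest has $n^{O(1)}$ nodes throughout the first $2^{L^2}$ rounds. Every round except the last adds a vertex to some domain. Hence the algorithm stops after $n^{O(1)}<2^{L^2}$ rounds.

Each $\phi$ is the maximum of zero and an affine function. So Step 1 is a convex quadratic program, which can be solved exactly in polynomial time~\cite{KTK}. Its coefficients involve only the input, the profile, the parameters, and the labels and capacities of nodes. They therefore have polynomial bit length. Correctness follows from Lemma~\ref{lem:correct}.
\end{proof}

\section{Maintaining Anchors}\label{sec:anchors}

In this section we prove Theorem~\ref{thm:anchors}. A small entry $s(v,a)$ means that $a$ would be a good anchor for $v$. The algorithm works in stages. Each stage serves as many rows as it can with a few large anchors, which are insensitive to changes in a few entries. It then adjusts prices so that every column has few small entries. The next stage has more anchors and replaces them more often, but their audiences are much smaller.

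\subsection{The Algorithm}

In this section, $i$ denotes a stage. Let $\delta_i=2^{-400^i}$ for $i\ge0$, and let $I$ be the least $i\ge1$ with $\delta_iN\le1$. Stage $i\in\{1,\dots,I\}$ has parameters
\[
r_i=400^{I-i},\qquad k_i=\lceil\delta_iN\rceil,\qquad h_i=\lceil\delta_i^4N\rceil,
\]
and a family $\cA_i$ of anchors. The alive anchors are those of $\cA_1,\dots,\cA_I$. By the choice of $I$, we have $1\le r_i\le r_1\le L$. We omit the subscript $i$ when the stage is clear. For a matrix $t$, let $\low_t(a)$ be the average of the $k$ smallest entries in column $a$.

In each round we start with vectors $\pi=\gamma=0$ in $\mathbb R^N$ and process the stages in order. At every moment, $t$ denotes the matrix
\[
t(v,a)=s(v,a)+\pi(a)-\gamma(v).
\]
Stage $i$ performs one covering step and then two repricing steps.
\begin{itemize}
\item \textbf{Cover.} For $A\in\cA_i$, set $p_A=\pi(A)-125r$. Replace each $\gamma(v)$ by the minimum of $\gamma(v)$ and all values $s(v,A)+p_A$ with $A\in\cA_i$. This adds $\max\big(0,\,125r-\min_{A\in\cA_i}t(v,A)\big)$ to row $v$ of $t$.
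\item \textbf{Reprice.} Let $\mu(a)=\min(20r,\low_t(a))$. For every $a$, add $20r-\mu(a)$ to both $\pi(a)$ and $\gamma(a)$. This adds $\mu(v)-\mu(a)$ to $t(v,a)$.
\end{itemize}
Let $t_i^0$ be the matrix at the start of stage $i$, and let $t_i^1,t_i^2,t_i^3$ be the matrices after its three steps. Thus $t_{i+1}^0=t_i^3$.

In some rounds, stage $i$ is \emph{rebuilt} just before it is processed. This happens in the first round, whenever an earlier stage is rebuilt, and whenever more than $\delta_i^{13}N^2/\Lambda$ changes of entries of $s$ have occurred since its last rebuild. Call an index $u$ a \emph{hub} if row $u$ and column $u$ of $t_i^1$ each contain at least $h$ entries that are at most $40r$.
\begin{itemize}
\item \textbf{Rebuild.} Discard all anchors of $\cA_i$. While the matrix $t_i^1$, computed from $t_i^0$ with the current $\cA_i$, has a hub $u$, add to $\cA_i$ the anchor
\[
A=\{a:t^1_i(u,a)\le40r\},\qquad\text{with }N_A=\min\big(N,\lfloor3\delta_{i-1}N\rfloor\big).
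\]
\end{itemize}
For $i=1$ the capacity is $N$. For $i\ge2$ it is positive, because $\delta_{i-1}N>1$.

\subsection{Analysis}

\begin{claim}\label{cl:inv}
The following hold at every moment of a round.
\begin{itemize}
\item[(i)] The matrix $t$ is nonnegative and satisfies the triangle inequality.
\item[(ii)] $\gamma\le\pi$ and $0\le\pi\le41L$. From the start of stage $i$ on, each $\gamma(v)$ increases by at most $41r_i$.
\item[(iii)] If $\gamma(v)<\pi(v)$, then some anchor already priced in this round has $s(v,A)+p_A\le\gamma(v)$.
\end{itemize}
\end{claim}
\begin{proof}
Adding nonnegative constants to rows preserves (i). Repricing clearly preserves the triangle inequality. That inequality also gives $\low_t(a)\le\low_t(v)+t(v,a)$. Hence $\mu(a)\le\mu(v)+t(v,a)$, and $t$ stays nonnegative.

Covering leaves $\pi$ unchanged, and can only lower $\gamma(v)$ to the value of an anchor. Repricing raises $\pi(v)$ and $\gamma(v)$ by the same amount, which lies in $[0,20r_i]$. Since $\sum_{i'\ge i}40r_{i'}\le41r_i$, we get (ii) and (iii).
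\end{proof}

\begin{claim}\label{cl:build}
A rebuild of stage $i$ creates at most $N/h\le\delta^{-4}$ anchors. Each consists of at least $h$ indices, all present.
\end{claim}
\begin{proof}
Suppose that $A$ is created from a hub $u$. At least $h$ rows $v$ have $t^1(v,u)\le40r$. Since $t^0\le t^1$, these rows have $t^0(v,A)\le80r$. Once $A$ is added, all their entries in $t^1$ are at least $45r$, and remain so during the rebuild. Thus no row is counted twice. Finally, $|A|\ge h$ by the definition of a hub, and each $a\in A$ has $s(u,a)\le40r+41L<\Lambda$, so $a$ is present.
\end{proof}

An \emph{epoch} of stage $i$ consists of a round in which it is rebuilt and all following rounds before its next rebuild. Fix an epoch. The \emph{drift} of a number computed in every round is its largest absolute deviation, during the epoch, from its value in the first round of the epoch. The drift of a row, column or matrix is the sum of the drifts of its entries.

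\begin{lemma}\label{lem:drift}
In an epoch of stage $i$, the matrices $t_i^0$ and $t_i^1$ have drift at most $\delta_i^5N^2$.
\end{lemma}
\begin{proof}
By the rule for rebuilding, $s$ has drift at most $\delta_i^{13}N^2$, and the families $\cA_1,\dots,\cA_i$ do not change during the epoch. Consider a stage $i'\le i$, with its parameters $\delta,h,k$. The amount that covering adds to a row has drift at most $1/h$ times the drift of that row. So covering multiplies the drift of the matrix by at most $1+N/h\le1+\delta^{-4}$. The number $\mu(a)$ has drift at most $1/k$ times the drift of column $a$. So repricing multiplies the drift of the matrix by at most $1+2N/k\le1+2/\delta$. The whole stage multiplies it by at most $\delta_{i'}^{-7}$, and $\prod_{i'\le i}\delta_{i'}^{-7}\le\delta_i^{-8}$.
\end{proof}

The next claim says that a column can keep many small entries after repricing only if the indices of those entries had many small entries in their own columns.

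\begin{claim}\label{cl:reprice}
Let $t'$ be obtained from $t$ by one repricing step, and suppose that $\low_{t'}(a)\le b$, where $0<b\le4r$. Then at least $k/2$ indices $v$ satisfy $\low_t(v)\le4b$ and $t(v,a)\le4b+20r$.
\end{claim}
\begin{proof}
Let $S$ be the set of rows of the $k$ smallest entries in column $a$ of $t'$. Since $t(S,a)\ge\low_t(a)\ge\mu(a)$,
\[
b\ge t'(S,a)=t(S,a)+\mu(S)-\mu(a)\ge\mu(S).
\]
So the average of $\mu(v)+t'(v,a)$ over $S$ is at most $2b$, and this quantity is at most $4b$ for at least half of $S$. For such $v$ we have $\mu(v)\le4b<20r$, so $\low_t(v)\le4b$. Also $t(v,a)\le t'(v,a)+\mu(a)\le4b+20r$.
\end{proof}

\begin{lemma}\label{lem:sparse}
In every round, every column of $t_i^3$ has fewer than $\delta_iN$ entries that are at most $r_i$.
\end{lemma}
\begin{proof}
Otherwise $\low_{t^3}(a)\le r$ for some $a$. By Claim~\ref{cl:reprice}, at least $k/2$ indices $a'$ have $\low_{t^2}(a')\le4r$. By the claim again, for each such $a'$, at least $k/2$ indices $u$ have $\low_{t^1}(u)\le16r$ and $t^1(u,a')\le36r$. For each such $u$, at least $k/2$ indices $v$ have $t^1(v,u)\le32r$. So there are at least $\delta^3N^3/8$ triples $(v,u,a')$ for which both $t^1(v,u)$ and $t^1(u,a')$ are at most $36r$.

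In the first round of the current epoch there was no hub. So at most $(h-1)N^2\le\delta^4N^3$ triples had both entries at most $40r$ in that round. Each of our remaining triples uses an entry whose drift is at least $4r\ge4$. By Lemma~\ref{lem:drift} there are at most $\delta^5N^2/4$ such entries, and each is used by at most $2N$ triples. Hence $\delta^3/8\le\delta^4+\delta^5/2$. This is false, since $\delta\le2^{-400}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anchors}]
By Claim~\ref{cl:build}, at most $IN\le n^2$ anchors are alive, and a round takes polynomial time.

(a) By Claim~\ref{cl:inv}(ii), prices lie in $[-125L,41L]$. The last stage has $h=1$, and it is rebuilt whenever an entry of $s$ changes. So $t_I^1$ never has a hub, and in particular all its diagonal entries are positive. For a present index $v$, this means that $\gamma(v)<\pi(v)$, which repricing preserves. By Claim~\ref{cl:inv}, at the end of the round
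\begin{equation}\label{eq:g}
g(v)\le\gamma(v)\le41L .
\end{equation}

(b) Let $A\in\cA_i$. Its life is one epoch of stage $i$. There is nothing to prove for $i=1$, so let $i\ge2$. Suppose that $v\in Y_A$ in some round, and let $\gamma^0$ be the vector $\gamma$ at the start of stage $i$ in that round. By~\eqref{eq:g} and Claim~\ref{cl:inv}(ii),
\[
t_i^0(v,A)+\gamma^0(v)-125r_i=s(v,A)+p_A\le g(v)+1\le\gamma^0(v)+42r_i .
\]
So $t_i^0(v,A)\le167r_i$ in that round. We count these indices $v$ in two groups, according to the value of $t_i^0(v,A)$ in the first round of the epoch.

If this value is at most $200r_i=r_{i-1}/2$, then in the first round $t_{i-1}^3(v,a)\le r_{i-1}$ for at least half of the indices $a\in A$. By Lemma~\ref{lem:sparse} and double counting, there are at most $2\delta_{i-1}N$ such $v$. Otherwise, row $v$ of $t_i^0$ has drift at least $33r_i|A|\ge\delta_i^4N$. By Lemma~\ref{lem:drift}, there are at most $\delta_iN$ such $v$. The total is at most $3\delta_{i-1}N$, as required.

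(c) Let $C=7200$ and $C'=3^C$. Since $\delta_i=\delta_{i-1}^{400}$, an anchor of stage $i$ has $(N_A/N)^C\le C'\delta_i^{18}$. By Claim~\ref{cl:build}, the anchors of one rebuild contribute at most $C'\delta_i^{14}$. The number of rebuilds of stage $i$ is at most
\[
1+\sum_{i'\le i}\frac{\Lambda R}{\delta_{i'}^{13}N^2}\le2\Lambda\delta_i^{-13}\Big(1+\frac R{N^2}\Big).
\]
Both bounds now follow from $\sum_{i\ge1}2\delta_i\le1$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:solve} and~\ref{thm:main}.

\begin{thebibliography}{99}\small
\bibitem{ABV} H. Aissi, C. Bazgan, D. Vanderpooten. Complexity of the min-max (regret) versions of min cut problems. \emph{Discrete Optimization}, 2008.
\bibitem{BBC} N. Bansal, A. Blum, S. Chawla. Correlation clustering. \emph{Machine Learning}, 2004.
\bibitem{Bar} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
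\bibitem{CS} D. Chakrabarty, C. Swamy. Approximation algorithms for minimum norm and ordered optimization problems. STOC 2019.
\bibitem{CGS} M. Charikar, N. Gupta, R. Schwartz. Local guarantees in graph cuts and clustering. IPCO 2017.
\bibitem{CGW} M. Charikar, V. Guruswami, A. Wirth. Clustering with qualitative information. \emph{J. Comput. Syst. Sci.}, 2005.
\bibitem{DEFI} E. Demaine, D. Emanuel, A. Fiat, N. Immorlica. Correlation clustering in general weighted graphs. \emph{Theor. Comput. Sci.}, 2006.
\bibitem{Fan} K. Fan. Maximum properties and inequalities for the eigenvalues of completely continuous operators. \emph{Proc. Natl. Acad. Sci. USA}, 1951.
\bibitem{GS} V. Guruswami, A. K. Sinop. Faster SDP hierarchy solvers for local rounding algorithms. FOCS 2012.
\bibitem{KMZ} S. Kalhan, K. Makarychev, T. Zhou. Correlation clustering with local objectives. NeurIPS 2019. arXiv:1902.10829.
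\bibitem{KZ} A. Kasperski, P. Zieli\'nski. On the approximability of minmax (regret) network optimization problems. \emph{Inf. Process. Lett.}, 2009. arXiv:0804.0396.
\bibitem{KTK} M. Kozlov, S. Tarasov, L. Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Comput. Math. Math. Phys.}, 1980.
\bibitem{LXZ} S. Li, C. Xu, R. Zhang. Polylogarithmic approximations for robust $s$-$t$ path. ICALP 2024.
\bibitem{LS} L. Lov\'asz, A. Schrijver. Cones of matrices and set-functions and 0--1 optimization. \emph{SIAM J. Optim.}, 1991.
\bibitem{MOT} Y. Makarychev, M. Ovsiankin, E. Tani. Approximation algorithms for $\ell_p$-shortest path and $\ell_p$-group Steiner tree. ICALP 2024. arXiv:2404.17669.
\bibitem{McS} E. J. McShane. Extension of range of functions. \emph{Bull. Amer. Math. Soc.}, 1934.
\bibitem{MPVX} G. Miller, R. Peng, A. Vladu, S. C. Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.
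\bibitem{MPX} G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
\bibitem{MABT} A. Miyauchi, F. Adriaens, F. Bonchi, N. Tatti. Multilayer correlation clustering. AISTATS 2026. arXiv:2404.16676.
\bibitem{PM} G. Puleo, O. Milenkovic. Correlation clustering and biclustering with locally bounded errors. ICML 2016.
\bibitem{RSDON} R. Rao K. N., J. Schl\"oter, S. Davies, A. Ouchene, Y. Nazari. Correlation clustering with random partial information. arXiv:2608.16315, 2026.
\bibitem{SA} H. Sherali, W. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \emph{SIAM J. Discrete Math.}, 1990.
\end{thebibliography}

\end{document}
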